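\documentclass{amsart}
\usepackage[top=1.25in, bottom=1.25in, left=0.9in, right=0.9in]{geometry}
\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\RR{\mathbb{R}}
\def\EE{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\QQ{\mathbb{Q}}
\def\WW{\mathbb{W}}
\def\FF{\mathbb{F}}
\def\OL{\mathbb{O}}
\def\AM{\mathbb{M}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cL{\mathcal{L}}
\def\one{\mathbf{1}}
\def\eps{\varepsilon}

\title[Conditional control without convexity]{Strong Solutions and Conditional Control without Convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a weak solution of $dX_t=b(t,X_t)dt+dW_t$ is strong as soon as $\int|b(t,X_t)|^2dt$ is almost surely finite. We use this to prove that open-loop and Markovian controls have the same value in P.L.~Lions' problem of conditional control with hard killing, for an arbitrary open set and arbitrary Borel data. No convexity, continuity or growth condition is needed. The equality can fail if square integrable drifts are replaced by $p$-integrable ones, for any $p<2$.
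\end{abstract}

\maketitle

\section{\textbf{Introduction}}

In his 2016 course at the Coll\`ege de France \cite{Lions}, P.L.~Lions introduced a control problem in which the cost at time $t$ is averaged only over those trajectories which have stayed in a domain $D$ until time $t$. He asked whether a controller who sees the whole past can do better than one who sees only the current state. Carmona and Lacker \cite{CL} showed that the answer is no when $D$ is bounded and smooth and the costs are continuous, of quadratic growth, and convex in the control. Independently, Jettkant \cite{Jettkant} reached the same conclusion for bounded measurable coefficients, which may depend on the conditional law, under an exterior cone condition on $D$ and a convexity and closedness condition on the set of attainable drifts and costs. Both proofs average the control given the current state and appeal to the mimicking theorem \cite{Gyongy,BS}, in the spirit of \cite{HL,Lacker}. Convexity makes the averaged control admissible and cheaper, and boundedness gives a strong solution through Veretennikov's theorem \cite{Veretennikov}.

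The purpose of this paper is to remove all of these assumptions from Lions' problem. The domain is any open set, and the drift and the costs are any Borel functions. The costs may be infinite, so arbitrary constraints on the actions are included. In this generality a control cannot be truncated, so we must solve in the strong sense an equation whose drift is only known to be square integrable along one weak solution. We prove that this is always possible (Theorem \ref{th:strong}). Nor can a control be averaged. Instead we switch rapidly between finitely many actions on a large set, and use one step of policy improvement on the complement, where nothing is bounded.

Other work on conditional control includes \cite{ALL} on feedback controls and large horizons, \cite{CLL} on soft killing, and \cite{CTZ} on the maximum principle. Rapid switching is a classical way to dispense with convexity for regular coefficients, see \cite{ENJ}, and \cite{Djete} for mean field problems without killing. Strong solutions for singular drifts have been constructed under Lebesgue, Kato, form-boundedness and Morrey conditions, for instance in \cite{KR,YZ,RZ,KM,Krylov}, and examples without strong solutions are given in \cite{HCR,LZ}. To our knowledge, it had not been shown that finite energy along the solution suffices by itself. The Markovian form of the drift is essential, since Tsirelson's path-dependent drift \cite{Tsirelson} is bounded.

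\section{\textbf{The Conditional Exit Control Problem}}
\label{se:problem}

We fix a horizon $T>0$, a nonempty open set $D\subset\RR^d$, a nonempty Polish space $A$ of actions, and Borel functions
\[
\beta:[0,T]\times D\times A\to\RR^d,\qquad f:[0,T]\times D\times A\to[-\infty,\infty],\qquad g:D\to[-\infty,\infty].
\]
The model of \cite{Lions,CL} has $A=\RR^d$ and $\beta(t,x,a)=a$. The space $(\Omega,\cF,\FF,\PP)$ satisfies the usual conditions and carries a $d$-dimensional $\FF$-Brownian motion $W$ and a $D$-valued $\cF_0$-measurable initial state $\xi$. We take the volatility to be the identity; a linear change of variables reduces any constant invertible matrix to this case. For a continuous path $x$, let $\tau(x)=\inf\{t\in[0,T]:x_t\notin D\}$, with $\inf\emptyset=\infty$. Nothing after this time enters the cost, so we stop the state there.

An \emph{open-loop control} is a progressively measurable $A$-valued process $\alpha$, together with a continuous adapted process $X$ such that, with $\tau=\tau(X)$,
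\begin{equation}\label{fo:state}
X_t=\xi+\int_0^{t\wedge\tau}\beta(s,X_s,\alpha_s)\,ds+W_{t\wedge\tau},
\qquad
\EE\int_0^{T\wedge\tau}|\beta(s,X_s,\alpha_s)|^2ds<\infty .
\end{equation}
We write $\OL$ for the set of these controls and suppress $X$ from the notation. The cost is
\[
J(\alpha)=\int_0^T\EE[f(t,X_t,\alpha_t)\,|\,\tau>t]\,dt+\EE[g(X_T)\,|\,\tau>T].
\]
Precisely, $J=J^+-J^-$, where $J^\pm$ is computed from $f^\pm$ and $g^\pm$, and we set $J(\alpha)=\infty$ if $\PP(\tau>T)=0$ or $J^+(\alpha)=\infty$.

A \emph{Markovian control} is a Borel function $\phi:[0,T]\times D\to A$ such that \eqref{fo:state}, with $\alpha_t=\phi(t,X_t)$ for $t<\tau$, has a strong solution, that is, one adapted to the augmented filtration of $(\xi,W)$. The set of these is $\AM$. The solution is unique by Theorem \ref{th:strong} below, so the cost $J(\phi)$ is well defined.

\begin{theorem}\label{th:main}
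For every open set $D$ and all Borel $\beta$, $f$ and $g$,
\[
\inf_{\phi\in\AM}J(\phi)=\inf_{\alpha\in\OL}J(\alpha).
\]
\end{theorem}

When convexity is available, each individual control can be replaced without error.

\begin{theorem}\label{th:convex}
Suppose that $\{(\beta(t,x,a),r):a\in A,\ r\in\RR,\ r\ge f(t,x,a)\}$ is convex for each $(t,x)$. Then for every $\alpha\in\OL$ with $J(\alpha)\in\RR$ there is $\phi\in\AM$ with $J(\phi)\le J(\alpha)$ and with the same sub-probability laws $\PP(X_t\in\cdot\,,\tau>t)$ for all $t\in[0,T]$.
\end{theorem}

Since the conditional laws are preserved, Theorem \ref{th:convex} also applies to coefficients which depend on $\cL(X_t\,|\,\tau>t)$: one freezes this flow and absorbs it into the time variable. It therefore extends the equivalence theorem of \cite{Jettkant} to arbitrary open sets and unbounded coefficients. We do not treat law-dependent coefficients without convexity, or non-constant volatility.

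Section \ref{se:strong} contains the result on strong solutions and Section \ref{se:mimicking} a mimicking theorem for arbitrary open sets. The two theorems are proved in Section \ref{se:proof}. Section \ref{se:sharp} shows that the exponent $2$ in \eqref{fo:state} is the exact threshold.

\section{\textbf{Finite Energy Solutions Are Strong}}
\label{se:strong}

Let $b:[0,T]\times\RR^d\to\RR^d$ be Borel. A \emph{finite energy solution} for $b$ is a continuous adapted process $Y$, on some filtered space with a Brownian motion $W$, such that almost surely
\begin{equation}\label{fo:sde}
Y_t=Y_0+\int_0^{t\wedge\tau(Y)}b(s,Y_s)\,ds+W_{t\wedge\tau(Y)},
\qquad \int_0^{T\wedge\tau(Y)}|b(s,Y_s)|^2ds<\infty .
\end{equation}
We allow $D=\RR^d$, and we allow $Y_0\notin D$, in which case $Y$ is constant.

\begin{theorem}\label{th:strong}
Two finite energy solutions with the same initial value and Brownian motion are indistinguishable. If there is a finite energy solution with initial law $\nu$ on some space, then there is one for any given $(Y_0,W)$ with $Y_0\sim\nu$. It is adapted to the augmented filtration of $(Y_0,W)$, and the law of $(Y,W)$ is determined by $b$ and $\nu$.
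\end{theorem}

Let $\WW_\nu$ be the law on $C([0,T];\RR^d)$ of Brownian motion with initial law $\nu$. If $X_t=X_0+\int_0^{t\wedge\tau}\gamma_sds+W_{t\wedge\tau}$ with $\gamma$ progressively measurable and $\int_0^{T\wedge\tau}|\gamma_s|^2ds<\infty$ a.s., we write $\tilde X_t=X_0+\int_0^{t\wedge\tau}\gamma_sds+W_t$. Then
\begin{equation}\label{fo:ac}
\cL(\tilde X)\ll\WW_{\cL(X_0)},
\end{equation}
as one sees by switching off $\gamma$ when its energy reaches $k$, applying Girsanov's theorem, and letting $k\to\infty$.

For a Borel vector field $b$ on $\RR\times\RR^d$ and $h>0$, put
\[
[b]_h=\sup_{(t,x)}\EE\int_0^h|b(t+s,x+W_s)|^2ds .
\]
For $b\in C_c^\infty(\RR\times\RR^d;\RR^d)$ and a continuous path $w$, let $\Phi^b(x,w)$ be the solution of $X_t=x+\int_0^tb(s,X_s)ds+w_t$. Let $\Lambda_{s,t}(x,w)$ be the Jacobian of the flow along it, so that $\partial_t\Lambda_{s,t}=\nabla b(t,X_t)\Lambda_{s,t}$ and $\Lambda_{s,s}=I_d$.

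The first lemma uses the idea of Beck, Flandoli, Gubinelli and Maurelli \cite{BFGM} that the moments of the derivative of the flow solve a closed parabolic system, which can be estimated in $L^2$. We add a Feynman--Kac weight, which makes this estimate hold for every drift. Bounds on the Jacobian are also the starting point of \cite{MMNPZ,RZ}.

\begin{lemma}\label{le:jacobian}
There are constants $\theta=\theta(d)>0$ and $C=C(d,T,h)$ such that, whenever $b\in C_c^\infty$ and $[b]_h\le\theta$,
\[
\EE|\Lambda_{s,t}(x,W)|^2\le Cs^{-1/4},\qquad x\in\RR^d,\quad 0<s\le t\le T.
\]
\end{lemma}

\begin{proof}
Let $q=d+1$, and fix an inner product on the finite dimensional space $\mathcal H$ of homogeneous polynomials of degree $2q$ in $y\in\RR^d$. The operators $L_{ij}=y_j\partial_{y_i}$ map $\mathcal H$ to itself. Fix $t$, a nonnegative $\rho\in C_c^\infty(\RR^d)$, and a constant $K\ge1$ to be chosen. With $X^{s,x}$ the diffusion with drift $b$ started at $(s,x)$, define $U(s,x)\in\mathcal H$ by
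\[
U(s,x)(y)=\EE\Big[e^{-K\int_s^t|b(r,X_r^{s,x})|^2dr}\,\rho(X^{s,x}_t)\,\big|\nabla_xX^{s,x}_t\,y\big|^{2q}\Big].
\]
The noise is additive, so each $x$-derivative of $X^{s,x}$ is bounded by a deterministic constant. Hence each $x$-derivative of $U$ is bounded by a multiple of $\PP(X_t^{s,x}\in\operatorname{supp}\rho)$, and $U(s,\cdot)$ is a Schwartz function, uniformly in $s\in[0,t]$. The Feynman--Kac formula for the pair $(X^{s,x},\nabla_xX^{s,x}y)$ reads
\[
\partial_sU+\tfrac12\Delta U+b\cdot\nabla U+\sum_{i,j}(\partial_jb_i)L_{ij}U-K|b|^2U=0 .
\]
Pair this equation with $U$ and integrate by parts, using
\[
\int(\partial_jb_i)\langle U,L_{ij}U\rangle\,dx=-\int b_i\big(\langle\partial_jU,L_{ij}U\rangle+\langle U,L_{ij}\partial_jU\rangle\big)dx .
\]
For a constant $C_0=C_0(d)$ we obtain
\[
\frac{d}{ds}\int|U|^2dx\ge\int\Big(|\nabla U|^2-2C_0|b||U||\nabla U|+2K|b|^2|U|^2\Big)dx .
\]
With $K=1+C_0^2$ the right side is nonnegative. Therefore $\|U(s,\cdot)\|_{L^2}\le\|U(t,\cdot)\|_{L^2}=C(d)\|\rho\|_{L^2}$.

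Now let $X=\Phi^b(x,W)$ and $I_s=\int_0^s|b(r,X_r)|^2dr$. For any nonnegative functional $\Psi$ of the path up to time $s$,
\begin{equation}\label{fo:girsanov}
\EE\big[e^{-I_s/2}\Psi(X)\big]\le\big(\EE[\Psi(x+W)^2]\big)^{1/2}.
\end{equation}
This follows from Girsanov's theorem and the Cauchy--Schwarz inequality, because the square of the Girsanov density multiplied by $\exp(-\int_0^s|b|^2)$ is again an exponential martingale. The density of $W_s$ is at most $(2\pi s)^{-d/2}$. So for a unit vector $y$, the Markov property and \eqref{fo:girsanov} give
\[
\EE\big[e^{-KI_t}\rho(X_t)|\Lambda_{s,t}y|^{2q}\big]=\EE\big[e^{-KI_s}U(s,X_s)(y)\big]\le C(d)\,s^{-d/4}\|\rho\|_{L^2}.
\]
By monotone convergence the resulting bound also holds for $\rho=(1+|\cdot-x|)^{-d}\in L^2$. H\"older's inequality then yields
\begin{equation}\label{fo:holder}
\EE|\Lambda_{s,t}y|^2\le C(d)\,s^{-d/(4q)}\Big(\EE\big[e^{KI_t/d}(1+|X_t-x|)\big]\Big)^{d/q}.
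\end{equation}
Set $\theta=1/(10K)$, so that $(4K+1)[b]_h\le1/2$. By \eqref{fo:girsanov} and Khasminskii's lemma, applied on successive intervals of length $h$,
\[
\big(\EE e^{2KI_T}\big)^2\le\EE\exp\Big((4K+1)\int_0^T|b(r,x+W_r)|^2dr\Big)\le2^{\lceil T/h\rceil}.
\]
Since $|X_t-x|\le\sqrt{TI_T}+|W_t|$, the last factor in \eqref{fo:holder} is at most $C(d,T,h)$.
\end{proof}

\begin{lemma}\label{le:stability}
Let $b$ be as in Lemma \ref{le:jacobian}. Let $Y_0$ be $\cF_0$-measurable, and let $e$ be progressively measurable with $\int_0^T|e_s|^2ds\le\delta^2\le1$ a.s. Then, with $H=\int_0^\cdot e_sds$ and $t\le T$,
\[
\EE\big|\Phi^b_t(Y_0,W+H)-\Phi^b_t(Y_0,W)\big|\le C(d,T,h)\,\delta .
\]
\end{lemma}

\begin{proof}
Let $\Gamma(x,w)^2=\int_0^t|\Lambda_{s,t}(x,w)|^2ds$. Differentiating the integral equation with respect to $\ell\in[0,1]$ gives
\[
\big|\partial_\ell\Phi^b_t(Y_0,W+\ell H)\big|=\Big|\int_0^t\Lambda_{s,t}(Y_0,W+\ell H)e_s\,ds\Big|\le\delta\,\Gamma(Y_0,W+\ell H).
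\]
Let $Z=\exp(-\ell\int_0^Te_s\cdot dW_s-\frac{\ell^2}2\int_0^T|e_s|^2ds)$. The law of $(Y_0,W+\ell H)$ under $Z\cdot\PP$ is the law of $(Y_0,W)$ under $\PP$, and $\EE Z^{-1}\le\exp(\delta^2)$. Thus
\[
\big(\EE\,\Gamma(Y_0,W+\ell H)\big)^2\le\EE[Z^{-1}]\,\EE[\Gamma(Y_0,W)^2]\le C
\]
by Lemma \ref{le:jacobian}. Integrate over $\ell$.
\end{proof}

The next lemma shows that an arbitrary drift satisfies the smallness condition after a modification which most paths of finite energy do not see. It is a space-time version of the reduction of smooth measures to the Kato class along a nest \cite{AM}.

\begin{lemma}\label{le:local}
Let $b$ be Borel, $r\le T$ and $\eps>0$, and let $G=\{w:\int_0^r|b(s,w_s)|^2ds<\infty\}$. There are $h>0$, a Borel set $G'\subset G$ with $\WW_\nu(G\setminus G')\le\eps$, and $b_n\in C_c^\infty$ with $[b_n]_h\le\theta$, such that
\[
\one_{G'}(w)\int_0^r|b-b_n|^2(s,w_s)\,ds\to0\quad\text{in $\WW_\nu$-probability.}
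\]
\end{lemma}

\begin{proof}
Redefine $b$ to be $0$ for times outside $[0,r]$. Put $\eta=\eps/4$ and $L=2/(\eta\theta)$. For $N\ge1$ let $v=|b|^2\one_{\{|b|>N\}}$ and
\[
u(t,x)=\EE_{t,x}\exp\Big(-L\int_t^rv(s,w_s)ds\Big),\qquad F=\{(t,x)\in[0,r]\times\RR^d:u(t,x)\ge\eta\},
\]
where $w$ is a Brownian motion started at $(t,x)$ under $\EE_{t,x}$. By the Markov property,
\[
\EE_{t,x}\int_t^rL(uv)(s,w_s)\,ds=\EE_{t,x}\int_t^rLv(s,w_s)\,e^{-L\int_s^rv(s',w_{s'})ds'}ds\le1 .
\]
It follows that $[b\one_F]_h\le N^2h+1/(L\eta)=\theta$ for $h=\theta/(2N^2)$. Negative starting times are covered by the Markov property at time $0$.

We now work under $\WW_\nu$ and choose $N$. Let $M$ and $M^N$ be the c\`adl\`ag martingales on $[0,r]$ with terminal values $\one_G$ and $\one_G\exp(-L\int_0^rv(s,w_s)ds)$. For each $t$ we have $u(t,w_t)\ge M^N_t$ a.s., so almost surely this holds for a.e.\ $t$. Optional stopping at the first time that $M\le2\eta$ gives
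\[
\WW_\nu\big(G\cap\{\inf_tM_t<2\eta\}\big)\le2\eta .
\]
By dominated convergence, $M^N_r\to M_r$ in $L^1$ as $N\to\infty$. Doob's inequality therefore provides $N$ with $\WW_\nu(\sup_t|M_t-M^N_t|>\eta)\le2\eta$. Hence the set
\[
G'=\{w\in G:(t,w_t)\in F\text{ for a.e. }t\in[0,r]\}
\]
satisfies $\WW_\nu(G\setminus G')\le4\eta=\eps$.

It remains to approximate $b\one_F$. It is square integrable for the measure $dt\,\WW_\nu(w_t\in dx)$ on $[0,r]\times\RR^d$, and this measure is absolutely continuous. So $b\one_F$ is a limit, in this $L^2$ space, of space-time mollifications of the fields $b\one_F\one_{\{|x|+|b|\le k\}}$. Truncation does not increase $[\,\cdot\,]_h$. Neither does mollification, by Jensen's inequality and translation invariance.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:strong}]
Let $Y^1,Y^2$ be finite energy solutions with the same $(Y_0,W)$. Let $\tau^i=\tau(Y^i)$ and $\nu=\cL(Y_0)$, and fix $r\le T$ and $\eta>0$. By \eqref{fo:ac}, we can choose $\eps$ in Lemma \ref{le:local} so small that $\PP(\tilde Y^i\in G\setminus G')\le\eta$ for $i=1,2$. With
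\[
e^{i,n}_s=b(s,Y^i_s)\one_{\{s<\tau^i\}}-b_n(s,\tilde Y^i_s)
\]
we have $\tilde Y^i=\Phi^{b_n}(Y_0,W+\int_0^\cdot e^{i,n}_sds)$. On $\{\tau^i>r\}$, the path $\tilde Y^i$ belongs to $G$ and agrees with $Y^i$ on $[0,r]$. Apply Lemma \ref{le:stability} to $e^{i,n}$, switched off when its energy reaches $\delta^2$. This gives
\[
\PP\big(\tau^i>r,\ |Y^i_r-\Phi_r^{b_n}(Y_0,W)|>\eta\big)\le\eta+\PP\Big(\tau^i>r,\ \tilde Y^i\in G',\ \int_0^r|e^{i,n}_s|^2ds\ge\delta^2\Big)+\frac{C\delta}{\eta},
\]
where $C$ does not depend on $n$ or $\delta$. The middle term tends to $0$ as $n\to\infty$, by Lemma \ref{le:local} and \eqref{fo:ac}. Sending $n\to\infty$ and then $\delta\to0$, we find
\[
\PP\big(\tau^1\wedge\tau^2>r,\ |Y^1_r-Y^2_r|>2\eta\big)\le2\eta .
\]
Since $\eta$ and $r$ are arbitrary and the paths are continuous, $Y^1=Y^2$ up to and including time $\tau^1\wedge\tau^2\wedge T$. Hence $\tau^1=\tau^2$ and $Y^1=Y^2$.

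The other assertions follow from the Yamada--Watanabe theorem, by which weak existence and pathwise uniqueness imply strong existence and joint uniqueness in law. It applies within our class because \eqref{fo:sde} is a condition on the joint law of $(Y,W)$; see \cite{Kurtz}.
\end{proof}

\section{\textbf{Mimicking in an Arbitrary Open Set}}
\label{se:mimicking}

In this section $\gamma$ is progressively measurable, $\tau=\tau(X)$, and
\begin{equation}\label{fo:ito}
X_t=\xi+\int_0^{t\wedge\tau}\gamma_s\,ds+W_{t\wedge\tau},\qquad\EE\int_0^{T\wedge\tau}|\gamma_s|^2ds<\infty .
\end{equation}
Note that $\{\tau>t\}=\{X_t\in D\}$. We set
\begin{equation}\label{fo:mb}
m_t=\PP(X_t\in\cdot\,,\tau>t),\qquad m(dt,dx)=dt\,m_t(dx),\qquad b(t,x)=\one_D(x)\,\EE[\gamma_t\,|\,X_t=x],
\end{equation}
with $b$ chosen jointly Borel. By Jensen's inequality, $b\in L^2(m)$.

As in \cite{CL}, we will mimic the stopped process. The difficulty, pointed out there, is that the mimicking process might return to $D$ after leaving it. We exclude this with the following duality estimate, which is close in spirit to \cite{BRS} and needs no regularity of $\partial D$.

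\begin{lemma}\label{le:duality}
Fix $t\in(0,T]$ and $\bar b\in C_c^\infty(\RR\times\RR^d;\RR^d)$. Let $u(s,x)$ be the probability that the diffusion with drift $\bar b$ started at $(s,x)$ stays in $D$ throughout $[s,t]$. If $\eps:=\|b-\bar b\|_{L^2(m)}\le1$, then
\[
|\PP(\tau>t)-\EE u(0,\xi)|\le3\eps .
\]
\end{lemma}

\begin{proof}
By interior parabolic regularity, $u$ is smooth on $(-\infty,t)\times D$ and satisfies $\partial_su+\frac12\Delta u+\bar b\cdot\nabla u=0$ there. Take bounded open sets $D_k\uparrow D$ with $\overline{D_k}\subset D_{k+1}$. Let $\sigma_k$ be the minimum of $(t-1/k)^+$ and the exit time from $D_k$, so that $\sigma_k\uparrow\sigma=t\wedge\tau$. We claim that
\begin{equation}\label{fo:boundary}
u(\sigma_k,X_{\sigma_k})\to\one_{\{\tau>t\}}\quad\text{a.s.}
\end{equation}
Consider first the diffusion with drift $\bar b$ in place of $X$. Then the left side is the conditional probability of $\{\tau>t\}$ given $\cF_{\sigma_k}$. The event $\{\tau>t\}=\{X_\sigma\in D\}$ belongs to $\bigvee_k\cF_{\sigma_k}$, so \eqref{fo:boundary} follows by martingale convergence. The law of that diffusion is equivalent to $\WW_{\cL(\xi)}$, and \eqref{fo:boundary} involves only the path up to $\tau$. By \eqref{fo:ac}, it therefore holds for $X$.

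It\^o's formula for $u^2$ gives
\[
\EE\int_0^{\sigma_k}|\nabla u|^2ds\le1+2\,\EE\int_0^{\sigma_k}|\nabla u|\,|\gamma_s-\bar b|\,ds,
\]
so the left side is bounded in $k$. Thus $I=\int_{[0,t)\times D}|\nabla u|^2dm$ is finite, and we may let $k\to\infty$ in It\^o's formula for both $u$ and $u^2$. In the limit the time integrals run over $\{s<t,\ X_s\in D\}$, so we can condition on $X_s$ and replace $\gamma$ by $b$. This yields
\begin{align*}
\PP(\tau>t)-\EE u(0,\xi)&=\int_{[0,t)\times D}\nabla u\cdot(b-\bar b)\,dm,\\
\PP(\tau>t)-\EE[u(0,\xi)^2]&=I+2\int_{[0,t)\times D}u\nabla u\cdot(b-\bar b)\,dm .
\end{align*}
The second identity gives $I\le1+2\sqrt I$, so $\sqrt I\le3$. The first then gives the lemma.
\end{proof}

\begin{proposition}\label{pr:mimicking}
With $b$ as in \eqref{fo:mb}, equation \eqref{fo:sde} has a unique finite energy solution $Y$ with $Y_0=\xi$. It is strong, and $\PP(Y_t\in\cdot\,,\tau(Y)>t)=m_t$ for every $t\in[0,T]$.
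\end{proposition}

\begin{proof}
We use \cite[Corollary 3.7]{BS}: an It\^o process whose drift and diffusion matrix are $dt\otimes\PP$-integrable has the same one-dimensional marginals as some weak solution of the equation whose drift and diffusion matrix are their conditional expectations given the current state. Applied to $X$, this gives a process $\hat X$ with drift $b(t,\hat X_t)$, diffusion matrix $\one_D(\hat X_t)I_d$, and $\cL(\hat X_t)=\cL(X_t)$ for all $t$.

Let $Y$ be $\hat X$ stopped at $\tau(\hat X)$. By L\'evy's characterization, $Y$ solves the equation in \eqref{fo:sde} for some Brownian motion. Its killed marginals $m'_t$ satisfy $m'_t\le m_t$, so $Y$ has finite expected energy. Now apply Lemma \ref{le:duality} to both $X$ and $Y$. Since $m'\le m$, we get
\[
|m_t(D)-m'_t(D)|\le6\|b-\bar b\|_{L^2(m)}
\]
whenever this norm is at most $1$. As $C_c^\infty$ is dense in $L^2(m)$, the measures $m_t'\le m_t$ have the same mass, and so they are equal. Theorem \ref{th:strong} transfers the solution to the original space.
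\end{proof}

\section{\textbf{Proofs of Theorems \ref{th:main} and \ref{th:convex}}}
\label{se:proof}

Fix $\alpha\in\OL$ with $J(\alpha)<\infty$, and write $S(t)=\PP(\tau(X)>t)\ge S(T)>0$. Let $m$, $b$ and $Y$ be as in Section \ref{se:mimicking}, with $\gamma_t=\beta(t,X_t,\alpha_t)$. Disintegrate
\[
dt\,\PP(X_t\in dx,\ \alpha_t\in da,\ \tau(X)>t)=m(dt,dx)\,\kappa(t,x,da),
\]
so that $b=\int\beta\,d\kappa$ holds $m$-a.e.

We use two standard facts. First, the mean of an integrable random vector with values in a set $K\subset\RR^n$ is a convex combination of $n+1$ points of $K$, whether or not $K$ is closed. Second, a Borel subset of a product of Polish spaces has a universally measurable selection over its projection, and such a selection agrees $m$-a.e.\ with a Borel map. This is the Jankov--von Neumann theorem, see \cite[Chapter 7]{BertsekasShreve}.

\subsection*{Proof of Theorem \ref{th:convex}}
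Since $J(\alpha)$ is finite, $f$ is integrable against $m\otimes\kappa$. Let $\bar f=\int f\,d\kappa$. For $m$-a.e.\ $(t,x)$, the point $(b,\bar f)(t,x)$ lies in the convex set of the statement. Select a Borel $\phi$ with $\beta(t,x,\phi(t,x))=b(t,x)$ and $f(t,x,\phi(t,x))\le\bar f(t,x)$ $m$-a.e. By Proposition \ref{pr:mimicking}, $\phi\in\AM$, its state process is $Y$, and its killed marginals are $m_t$. Hence $J(\phi)\le J(\alpha)$. \qed

\medskip
We turn to Theorem \ref{th:main}. A Markovian control defines an open-loop control with the same cost, so it is enough to show that
\begin{equation}\label{fo:goal}
\inf_{\phi\in\AM}J(\phi)\le J(\alpha).
\end{equation}
Replacing $f,g$ by $f\vee(-N),g\vee(-N)$ can only increase the cost of a control, and the modified cost of $\alpha$ decreases to $J(\alpha)$ as $N\to\infty$. Adding $N$ to both functions adds $N(T+1)$ to every cost. We may therefore assume that $f,g\ge0$.

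\subsection*{Reduction to finitely many actions}
Fix $\eps>0$. We freeze the survival probability and add a small energy penalty, setting
\[
c(t,x,a)=\frac{f(t,x,a)}{S(t)}+\eps\big(|\beta(t,x,a)|^2+|b(t,x)|^2\big),\qquad\bar c=\int c\,d\kappa\in L^1(m).
\]
Apply the two facts above to the vector $(\beta,c)\in\RR^{d+1}$. We obtain a Borel set $O\subset[0,T]\times D$ of full $m$-measure, and Borel maps $a_i:O\to A$ and $\lambda_i:O\to[0,1]$ for $1\le i\le d+2$, with the following properties. The functions $\beta_i(t,x)=\beta(t,x,a_i(t,x))$ and $c_i(t,x)=c(t,x,a_i(t,x))$ are finite, and on $O$
\begin{equation}\label{fo:atoms}
\sum_i\lambda_i=1,\qquad\sum_i\lambda_i\beta_i=b,\qquad\sum_i\lambda_ic_i=\bar c .
\end{equation}

From now on $\tau=\tau(Y)$, the filtration $(\cF_t)$ is the augmented filtration of $(\xi,W)$, and $\cF=\cF_T$. For a function $\psi$ on $O$, we write $\psi_t$ for the process equal to $\psi(t,Y_t)$ when $(t,Y_t)\in O$ and to $0$ otherwise. Almost surely, $(t,Y_t)\in O$ for a.e.\ $t<\tau\wedge T$. By Proposition \ref{pr:mimicking}, the nonnegative random variable
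\[
R=\int_0^T\bar c_t\,dt+\frac{g(Y_T)}{S(T)}\one_{\{\tau>T\}}
\]
satisfies
\begin{equation}\label{fo:ER}
\EE R\le J(\alpha)+2\eps\,\EE\int_0^{T\wedge\tau(X)}|\gamma_t|^2dt .
\end{equation}

The next lemma supplies a substitute for the gradient of the cost-to-go. Results of this type go back to \cite{CJPS}.

\begin{lemma}\label{le:gradient}
There is a Borel function $z:O\to\RR^d$ with $\int_0^T|z_t|^2dt<\infty$ a.s.\ such that $M_t:=\EE[R\,|\,\cF_t]=M_0+\int_0^tz_s\cdot dW_s$.
\end{lemma}

\begin{proof}
By martingale representation, $M=M_0+\int_0^\cdot\zeta_s\cdot dW_s$ with $\int_0^T|\zeta_s|^2ds<\infty$ a.s. Since $R$ is $\cF_{\tau\wedge T}$-measurable, $\zeta$ vanishes after $\tau$. Let $\cG_s$ be the completed $\sigma$-field generated by $Y_s$ and $(W_t-W_s)_{t\ge s}$. It is conditionally independent of $\cF_s$ given $Y_s$. Theorem \ref{th:strong}, applied on $[s,T]$, shows that $(Y_t)_{t\ge s}$ is $\cG_s$-measurable. Consequently
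\[
M_t=\int_0^t\bar c_r\,dr+\EE\Big[R-\int_0^t\bar c_r\,dr\,\Big|\,Y_t\Big],
\]
and $M_t-M_s$ is $\cG_s$-measurable for $t\ge s$. The same is then true of $\int_s^t\zeta_rdr=[M,W]_t-[M,W]_s$. By Lebesgue's differentiation theorem, for a.e.\ $s$ the variable $\zeta_s$ is measurable with respect to both $\cG_s$ and $\cF_s$, and hence is a.s.\ a function of $Y_s$. To get a jointly Borel version, compose $\zeta$ with a homeomorphism of $\RR^d$ onto the open unit ball and condition on $(s,Y_s)$ under $ds\otimes\PP$.
\end{proof}

\subsection*{Policy improvement}
On $O$ define
\[
\Delta_i=(\beta_i-b)\cdot z+c_i-\bar c .
\]
By \eqref{fo:atoms}, $\sum_i\lambda_i\Delta_i=0$. So at each point there is a smallest index $i_*$ with $\Delta_{i_*}\le0$. For every $i$ we have
\begin{equation}\label{fo:coercive}
c_i\ge\frac\eps2|\beta_i-b|^2 .
\end{equation}
Thus $\delta^*=\beta_{i_*}-b$ satisfies $\frac\eps2|\delta^*|^2\le\bar c+|\delta^*||z|$, which implies
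\begin{equation}\label{fo:deltastar}
|\delta^*|^2\le\frac{4\bar c}{\eps}+\frac{4|z|^2}{\eps^2},\qquad\text{and so}\qquad\int_0^T|\delta^*_t|^2dt<\infty\quad\text{a.s.}
\end{equation}
Let $O_k=\{(t,x)\in O:\max_i(|\beta_i-b|+|\Delta_i|)\le k\}$. These sets increase to $O$.

\begin{lemma}\label{le:improve}
Let $\iota:O\to\{1,\dots,d+2\}$ be Borel, with $\iota=i_*$ outside $O_k$. Put $\delta=\beta_\iota-b$ and
\[
Z_t=\exp\Big(\int_0^t\delta_s\cdot dW_s-\frac12\int_0^t|\delta_s|^2ds\Big),\qquad
R^\iota=\int_0^T(c_\iota)_t\,dt+\frac{g(Y_T)}{S(T)}\one_{\{\tau>T\}} .
\]
Then $\QQ=Z_T\cdot\PP$ is a probability measure, and
\begin{equation}\label{fo:improve}
\eps\,\EE[Z_T\log Z_T]\le\EE^\QQ R^\iota\le\EE R+\EE^\QQ\int_0^T(\one_{O_k}\Delta_\iota)_t\,dt\le\EE R+kT .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{fo:deltastar}, $\int_0^T|\delta_t|^2dt<\infty$ a.s., so $Z$ is well defined. Also $c_\iota\le\bar c+k+|\delta||z|$, so the process
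\[
V_t=M_t+\int_0^t(c_\iota-\bar c)_s\,ds=M_0+\int_0^tz_s\cdot(dW_s-\delta_sds)+\int_0^t(\Delta_\iota)_s\,ds
\]
is finite. It satisfies $V_t\ge\int_0^t(c_\iota)_sds\ge0$ and $V_T=R^\iota$.

Let $\sigma\le T$ be a stopping time with $\EE Z_\sigma=1$, and let $\QQ_\sigma=Z_\sigma\cdot\PP$. Under $\QQ_\sigma$, the process $V-\int_0^\cdot(\Delta_\iota)_sds$ stopped at $\sigma$ is a local martingale. It is bounded below by $-kT$, because $\Delta_\iota\le\one_{O_k}\Delta_\iota\le k$. It is therefore a supermartingale. Together with \eqref{fo:coercive}, this gives
\begin{equation}\label{fo:stopped}
\frac\eps2\,\EE^{\QQ_\sigma}\int_0^\sigma|\delta_t|^2dt\le\EE^{\QQ_\sigma}V_\sigma\le\EE R+\EE^{\QQ_\sigma}\int_0^\sigma(\one_{O_k}\Delta_\iota)_t\,dt\le\EE R+kT .
\end{equation}
The left side, being finite, equals $\eps\,\EE[Z_\sigma\log Z_\sigma]$.

Apply this to $\sigma_j=T\wedge\inf\{t:\int_0^t|\delta_s|^2ds\ge j\}$. The entropy bound shows that $(Z_{\sigma_j})_j$ is uniformly integrable. Almost surely $\sigma_j=T$ for large $j$, so $\EE Z_T=1$. Now \eqref{fo:stopped} with $\sigma=T$ is \eqref{fo:improve}.
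\end{proof}

\subsection*{Rapid switching}
Write $\{s\}$ for the fractional part of $s$. Define $\iota^{k,n}=i_*$ outside $O_k$, and on $O_k$ let
\[
\iota^{k,n}(t,x)=i\quad\text{if}\quad\sum_{j<i}\lambda_j(t,x)\le\{nt\}<\sum_{j\le i}\lambda_j(t,x).
\]
Let $Z^{k,n}$ and $\QQ^{k,n}$ be given by Lemma \ref{le:improve}, and let $H^{k,n}=\one_{O_k}\,(\beta_{\iota^{k,n}}-b,\ \Delta_{\iota^{k,n}})$. This is an $\RR^{d+1}$-valued function bounded by $k$.

\begin{lemma}\label{le:switch}
For each $k$, $\displaystyle\lim_{n\to\infty}\EE^{\QQ^{k,n}}\sup_{t\le T}\Big|\int_0^tH^{k,n}_s\,ds\Big|=0$.
\end{lemma}

\begin{proof}
For any Borel function $\lambda$ with values in $[0,1]$, the indicator of the set where $\{nt\}<\lambda(t,x)$ converges to $\lambda$ weakly-$*$ in $L^\infty(dt\,dx)$. This is elementary for constant $\lambda$, hence true for finitely valued $\lambda$, and it follows in general by approximation from above and below. By \eqref{fo:atoms}, we deduce that $H^{k,n}\to0$ weakly-$*$.

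Under $\WW_\nu$ with $\nu=\cL(\xi)$, the second moment of $\int_0^tH^{k,n}(s,w_s)ds$ is the integral of $H^{k,n}(s,x)\cdot H^{k,n}(s',x')$ against a fixed integrable function of $(s,x,s',x')$. Approximating this function in $L^1$ by finite sums of tensor products, we see that the second moment tends to $0$. The integrals are $k$-Lipschitz in $t$, so they tend to $0$ uniformly in $t$, in $\WW_\nu$-probability. By \eqref{fo:ac}, the supremum in the statement tends to $0$ in $\PP$-probability. It is bounded by $kT$, and $(Z_T^{k,n})_n$ is uniformly integrable by \eqref{fo:improve}. The lemma follows.
\end{proof}

\subsection*{Proof of \eqref{fo:goal}}
Choose $n(k)$ so that the expectation in Lemma \ref{le:switch} is at most $1/k$. Write $\iota^k$, $\delta^k$, $Z^k$, $\QQ^k$ and $R^k$ for the corresponding objects. By \eqref{fo:improve},
\begin{equation}\label{fo:costk}
\eps\,\EE[Z^k_T\log Z^k_T]\le\EE^{\QQ^k}R^k\le\EE R+1/k .
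\end{equation}
In particular, $(Z_T^k)_k$ is uniformly integrable.

We first show that the survival probabilities converge. We have
\[
\sup_{t\le T}\Big|\int_0^t\delta^k_s\,ds\Big|\le\sup_{t\le T}\Big|\int_0^tH_s^{k,n(k)}ds\Big|+\int_0^T(\one_{O\setminus O_k}|\delta^*|)_s\,ds .
\]
The last term tends to $0$ $\PP$-a.s.\ by \eqref{fo:deltastar}, and hence in $\QQ^k$-probability by uniform integrability. So the left side tends to $0$ in $\QQ^k$-probability. The process $W^k=W-\int_0^\cdot\delta^k_sds$ is a $\QQ^k$-Brownian motion, and $\QQ^k=\PP$ on $\cF_0$. Therefore the law of $(\xi,W)$ under $\QQ^k$ converges weakly to its law under $\PP$.

By the Dunford--Pettis theorem, $(Z^k_T)_k$ is relatively weakly compact in $L^1(\cF_T)$. Since $(\xi,W)$ generates $\cF_T$, the only possible limit point is $1$. Thus $\QQ^k(B)\to\PP(B)$ for \emph{every} $B\in\cF_T$. This applies to the events $\{\tau>t\}$ and $\{\tau\ge t\}$, because $Y$ is a strong solution. The monotone functions $S_k(t)=\QQ^k(\tau>t)$ and their left limits therefore converge pointwise to those of $S$. As in the Glivenko--Cantelli theorem, it follows that
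\begin{equation}\label{fo:survival}
\sup_{t\le T}|S_k(t)-S(t)|\to0 .
\end{equation}

Finally, let $\phi^k=a_{\iota^k}$ on $O$, and let $\phi^k$ be a fixed action elsewhere. Under $\QQ^k$, the process $Y$ solves \eqref{fo:sde} with Brownian motion $W^k$ and drift $\beta(t,x,\phi^k(t,x))$. Its expected energy is at most $\eps^{-1}\EE^{\QQ^k}R^k<\infty$. By Theorem \ref{th:strong}, $\phi^k$ belongs to $\AM$, and its state process has the law of $Y$ under $\QQ^k$. Since $f,g\ge0$,
\[
J(\phi^k)\le\Big(\sup_{t\le T}\frac{S(t)}{S_k(t)}\Big)\,\EE^{\QQ^k}R^k .
\]
By \eqref{fo:costk}, \eqref{fo:survival} and $S(T)>0$, we get $\limsup_kJ(\phi^k)\le\EE R$. Using \eqref{fo:ER} and letting $\eps\to0$ proves \eqref{fo:goal}, and with it Theorem \ref{th:main}. \qed

\section{\textbf{The Exponent Two Is Sharp}}
\label{se:sharp}

Define $\OL_p$ and $\AM_p$ by replacing the exponent $2$ in \eqref{fo:state} by $p$. For $p<2$ uniqueness may fail, and an element of $\AM_p$ is then a function $\phi$ together with any one of its strong solutions.

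\begin{proposition}
If $2\le p<\infty$, then $\inf_{\AM_p}J=\inf_{\OL_p}J$ for all data. If $1\le p<2$, this equality can fail, even with bounded costs.
\end{proposition}

\begin{proof}
Let $p\ge2$ and let $\alpha\in\OL_p$ have $J(\alpha)<\infty$. Reduce to $f,g\ge0$ as before, and apply Theorem \ref{th:main} with running cost $f+\eps|\beta|^p$. A Markovian control whose modified cost is finite belongs to $\AM_p$, and the modified cost of $\alpha$ tends to $J(\alpha)$ as $\eps\to0$. This proves the first claim.

For $p<2$ we use the non-uniqueness of the Bessel equation \cite{Cherny}. Take $d=T=1$, $D=(-\infty,1)$, $\xi=0$, a single action, and
\[
\beta=x^{-1}\one_{\{x\ne0\}},\qquad f=\one_{\{x<0\}},\qquad g=\one_{\{x>0\}} .
\]
Suppose that $\cF_0$ supports a fair coin. Any solution $X$ spends zero time at the origin before $\tau$, by the occupation times formula. It\^o's formula then shows that, up to $\tau$, $X^2$ is a squared Bessel process of dimension three. So $X$ never returns to $0$, and its sign is constant on $(0,1]$. For a strong solution, Blumenthal's law makes this sign deterministic, and either sign gives $J=1$. Thus $\inf_{\AM_p}J\ge1$.

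Let $\rho^\pm$ be the three-dimensional Bessel processes started from $0$ and driven by $\pm W$. Both $\rho^+$, stopped on reaching $1$, and $-\rho^-$ are solutions. They are admissible, because $\EE[(\rho_t^\pm)^{-p}]=C_pt^{-p/2}$ is integrable on $[0,1]$. Let the coin choose between them. With $s(t)=\PP(\max_{[0,t]}\rho^+<1)$, the conditional probability that $X_t>0$ given survival is $\pi(t)=s(t)/(1+s(t))$. This function is nonincreasing, and $\pi(0+)=1/2>\pi(1)$. The resulting open-loop control therefore has cost
\[
\int_0^1(1-\pi(t))\,dt+\pi(1)=1-\int_0^1(\pi(t)-\pi(1))\,dt<1 . \qedhere
\]
\end{proof}

\begin{remark}
The example can be written with $A=\RR$ and $\beta(t,x,a)=a$, by setting $f=\infty$ unless $a=x^{-1}\one_{\{x\neq0\}}$. It also shows that Theorem \ref{th:strong} is false if $|b|^2$ is replaced by $|b|^p$ for any $p<2$.
\end{remark}

\end{document}
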